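\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\hG}{\widehat G}
\newcommand{\hH}{\widehat H}
\newcommand{\cP}{\mathcal P}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}
\title{An Overfull-Type Criterion for Every Maximum Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent\emph{\textbf{Abstract}.}
The Overfull Conjecture predicts that a graph of order $n$ and maximum degree $\Delta>n/3$ is $\Delta$-edge-colorable unless some odd set spans too many edges. Chen, Folz and Shan proved this criterion for large graphs down to $\Delta\approx n/4$ and showed that it fails below that point. We give a criterion that is exact for all $n$ and $\Delta$. Given a vertex partition, call an assignment of $\Delta$ colors to the edges an \emph{outline coloring} if no color has more than $|X|$ edge-ends in any part $X$. An overfull set rules this out for a partition with at most two parts. We prove that every graph has a partition into at most $\lceil n/\Delta\rceil^C$ parts, computable in polynomial time, that admits an outline coloring if and only if the graph is $\Delta$-edge-colorable. Here $C$ is an absolute constant, and $\Omega(n/\Delta)$ parts can be necessary. It follows that the chromatic index is computable in polynomial time when $\Delta\ge\eps n$ for any fixed $\eps>0$, and even when $\Delta\ge n/(\log n)^c$ for an absolute constant $c>0$. We also show that, for $\Delta\ge n^{1-c}$, the overfull criterion itself can fail only if there are four disjoint large sets with sparse boundaries. Finally, Vizing's Average Degree and Independence Number Conjectures hold up to additive constants when $\Delta\ge\eps n$.

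\tableofcontents

\section{Introduction}
Graphs are finite and simple. Multigraphs are loopless, and their \emph{multiplicity} is the largest number of edges joining two vertices. Let $[m]=\{1,\dots,m\}$. By a \emph{$\Delta$-coloring} of a multigraph $G$ we mean an arbitrary map $E(G)\to[\Delta]$. It is \emph{proper at $v$} if the edges at $v$ have distinct colors, and \emph{proper} if this holds at every vertex. The \emph{chromatic index} $\chi'(G)$ is the least number of colors in a proper coloring.

Vizing~\cite{Viz64} showed that a graph of maximum degree $\Delta$ has chromatic index $\Delta$ (\emph{class~1}) or $\Delta+1$ (\emph{class~2}), and Holyer~\cite{Hol} showed that it is NP-complete to tell which. A vertex set $X$ is \emph{$\Delta$-overfull} if it spans more than $\Delta\lfloor|X|/2\rfloor$ edges. Such a set forces class~2. The Overfull Conjecture of Chetwynd and Hilton~\cite{CH} says that there is no other obstruction when the order $n$ is less than $3\Delta$.

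For large $n$, Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} settled the case of regular graphs with $\Delta\ge n/2$, and Chen, McDonald and Shan~\cite{CMS} proved the conjecture for $\Delta\ge(1+\eps)n/2$. Building on earlier work of Chen and Shan and of Folz, Chen, Folz and Shan~\cite[Theorem~1.1]{CFS} then proved that, for all sufficiently large $n$, a class~2 graph with no $\Delta$-overfull set satisfies
\begin{equation}\label{eq:CFS}
 n\ge8\lfloor\Delta/2\rfloor+9 .
\end{equation}
They showed that \eqref{eq:CFS} is sharp, and they obtained a sharp bound near $5\Delta$ for regular graphs. To go below these thresholds one must therefore admit further obstructions. We show that one family of obstructions suffices at every density.

An \emph{end} is an edge together with one of its endpoints. Let $\cP$ be a partition of $V(G)$. An \emph{outline $\Delta$-coloring for $\cP$} is a $\Delta$-coloring in which every color has at most $|X|$ ends in each part $X\in\cP$. An edge inside $X$ counts twice. This is an $f$-coloring, in the sense of Hakimi and Kariv~\cite{HK}, of the amalgamated graph; the name follows Hilton's method of amalgamations~\cite{Hil}. Whether an outline coloring exists depends only on the sizes of the parts and the numbers of edges in and between them. A proper coloring is an outline coloring for every partition. If $X$ is $\Delta$-overfull, then the partition into $X$ and its complement has no outline $\Delta$-coloring.

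\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $k\ge2$ and $\Delta\ge1$ be integers, and let $G$ be a multigraph of order $n\le k\Delta$, maximum degree at most $\Delta$, and multiplicity at most $k$. In time polynomial in $n+\Delta$ one can find a partition $\cP$ of $V(G)$ into at most $k^C$ parts such that $\chi'(G)\le\Delta$ if and only if $G$ has an outline $\Delta$-coloring for $\cP$.
\end{theorem}

No lower bound on $n$ is assumed. For a graph of maximum degree $\Delta$ we may take $k=\lceil n/\Delta\rceil$. Thus every class~2 graph with $\Delta\ge\eps n$ has an obstruction with a bounded number of parts, whereas two parts suffice in the range of~\cite{CFS}. The bound is best possible up to the value of $C$: for every $\Delta\ge3$, Proposition~\ref{prop:sharp} gives arbitrarily large graphs that require $(n-1)/(8\Delta)$ parts. We have not optimized $C$, and we do not know whether $O(k)$ parts always suffice. The Overfull Conjecture for small orders remains open.

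Our second theorem locates the graphs for which the overfull criterion fails.

\begin{theorem}\label{thm:four}
There is an absolute constant $C'$ with the following property. Let $k\ge2$ be an integer, and let $G$ be a class~2 graph of order $n\le k\Delta$ and maximum degree $\Delta\ge k^{C'}$ with no $\Delta$-overfull set. Then there are four disjoint vertex sets, not covering $V(G)$, each of which has at least $2\lfloor\Delta/2\rfloor+2$ vertices and at most $k^{C'}\Delta$ edges leaving it.
\end{theorem}

Counting vertices gives \eqref{eq:CFS}, so this statement strengthens the main theorem of~\cite{CFS}. It is not an independent proof of that theorem, since we deduce it from Theorem~\ref{thm:main} and results in~\cite{CFS}. The proof of Theorem~\ref{thm:main} uses only classical tools. Looking at the smallest of the four sets gives the following corollary.

\begin{corollary}\label{cor:expander}
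Let $G$ be a graph of order $n\le k\Delta$ and maximum degree $\Delta\ge k^{C'}$. Suppose that more than $k^{C'}\Delta$ edges leave every set $X$ with $\Delta<|X|\le n/4$. Then $G$ is of class~1 if and only if it has no $\Delta$-overfull set.
\end{corollary}

The corollary applies for $\Delta\ge n^{1-c}$, with an absolute constant $c>0$. When $\Delta\ge\eps n$, it asks only for a constant number of outgoing edges per vertex. Earlier results for well-connected graphs include those of Glock, K\"uhn and Osthus~\cite{GKO} on dense quasirandom graphs of even order. The results of~\cite{FJ,FFMYZ} on regular spectral expanders allow much smaller degrees, but require much stronger expansion.

The polynomial-time algorithm of~\cite{CFS} for $\Delta\ge2\lfloor(n-1)/8\rfloor$ also extends to every positive density.

\begin{corollary}\label{cor:algorithm}
The chromatic index of a graph of order $n$ and maximum degree $\Delta\ge1$ can be computed in time $2^{k^{O(1)}}n^{O(1)}$, where $k=\lceil n/\Delta\rceil$. This is polynomial when $\Delta\ge n/(\log n)^c$, for an absolute constant $c>0$.
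\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:decide} to the partition from Theorem~\ref{thm:main}, and use Vizing's theorem.
\end{proof}

A class~2 graph of maximum degree $\Delta$ is \emph{$\Delta$-critical} if each proper subgraph has chromatic index at most $\Delta$. Vizing~\cite{Viz68} conjectured that such a graph has average degree at least $\Delta-1+3/n$ and independence number at most $n/2$. Cao and Chen~\cite{CC} proved that the average degree is $(1-o(1))\Delta$, and both conjectures are proved in~\cite{CFS} in the range of that paper. For all $\Delta\ge\eps n$ we obtain them up to additive constants.

\begin{corollary}\label{cor:critical}
A $\Delta$-critical graph $H$ of order $n\le k\Delta$, where $k\ge2$ is an integer, has average degree greater than $\Delta-k^C$ and independence number less than $(n+k^C)/2$.
\end{corollary}
\begin{proof}
Lemma~\ref{lem:critical} gives $2e(H)>\Delta n-k^C\Delta$. Moreover $\Delta<n$, and $e(H)\le\Delta(n-|I|)$ for every independent set $I$.
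\end{proof}

Section~\ref{sec:main} constructs the partition and derives the two main theorems from Theorems~\ref{thm:boundary} and~\ref{thm:extend}. Section~\ref{sec:prelim} collects the tools. Sections~\ref{sec:boundary} and~\ref{sec:extend} prove these two auxiliary theorems, and Section~\ref{sec:sharp} gives the lower bound on the number of parts.

\section{Proof of the main theorems}\label{sec:main}
We single out a sparse set $F$ of boundary edges. An outline coloring is first turned into a proper coloring of $F$, together with a numerical plan for the other edges. We then construct a proper coloring of the whole graph from this plan. The division into these two stages, the use of leaves to record missing colors, and balancing along alternating trails all follow~\cite{CFS}. The second stage in~\cite{CFS} uses absorption. To keep all losses polynomial, we instead split most of the graph into regular bipartite subgraphs along random bipartitions, an idea used for pseudorandom graphs in~\cite{FJ,FFMYZ}.

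Let $\hG$ be obtained from $G$ by joining each vertex $v$ to $\Delta-d_G(v)$ new leaves. Let $W$ be the set of these leaves, and call their edges \emph{pendant}. Every vertex of $G$ has degree $\Delta$ in $\hG$. A \emph{bundle} of a vertex partition is the set of all edges between two given parts, or inside one given part. For an edge set $B$, let $d_B(v)$ be the number of its edges at $v$, and let $V(B)$ be the set of their endpoints. We write $x=(1\pm\eta)y$ if $|x-y|\le\eta y$. All implied constants are absolute.

\subsection{Clusters and boundary edges}\label{sec:setup}
Let $G,k,\Delta$ be as in Theorem~\ref{thm:main}. After replacing $k$ by a fixed power, we may assume that it exceeds any given absolute constant. Set
\[
 \eps=k^{-40},\qquad L=\eps^{-4}.
\]
In this subsection, in Theorems~\ref{thm:boundary} and~\ref{thm:extend}, and in their proofs, we assume that $\Delta\ge L^{C_0}$ for a large absolute constant $C_0$. Thus every power of $L\log\Delta$ that occurs is smaller than every positive power of $\Delta$ that occurs.

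Set $D_0=W$. For $j=0,1,2$, obtain $D_{j+1}$ from $D_j$ by adding every vertex of $G$ with at least $\Delta/4$ edges to $D_j$. Two vertices of $G$, possibly equal, are \emph{related} if they have at least $\Delta/k^4$ common neighbors in $G$.

\begin{lemma}\label{lem:clusters}
In polynomial time one can find a partition $V(\hG)=X_0\cup\dots\cup X_p$, with $0\le p\le4k^6$ and $W\subseteq X_0\subseteq D_3$, and \emph{cores} $X_i^\circ\subseteq X_i$, such that for each $i\in[p]$:
\begin{enumerate}
\item every vertex of $X_i$ is related to at least $\Delta/k^9$ vertices of $X_i^\circ$;
\item every vertex of $X_i^\circ$ is related to at least $\frac89|X_i^\circ|$ vertices of $X_i^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use dependent random choice~\cite{FS}. Let $Y$ consist of the vertices outside $D_1$ that are not yet in a core, and suppose that $|Y|\ge\Delta/k^3$. Each of them has at least $\Delta/(2k)$ neighbors in $G$. For a uniformly random $z\in V(G)$, let $A$ be the set of neighbors of $z$ in $Y$, and let $b$ count the ordered unrelated pairs in $A$. With $\mu=|Y|\Delta/(2kn)$, we have $\mathbb E|A|\ge\mu$ and
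\[
 \mathbb Eb\le|Y|^2\Delta/(k^4n)\le4\mu^2/k .
\]
Hence some $z$ gives $|A|^2\ge100b+\mu^2/2$. Delete the vertices of $A$ that are unrelated to more than $|A|/10$ members of $A$. At most $|A|/10$ vertices are deleted. The remaining set satisfies~(2) and has at least $\mu/2\ge\Delta/(4k^5)$ vertices, so it also satisfies~(1). Make it a core and repeat. The process stops with at most $4k^6$ cores and $|Y|<\Delta/k^3$.

Let $X_0$ consist of the vertices of $D_3$ in no core. Let $v$ be a vertex in neither $D_3$ nor a core. It has at least $\Delta/(2k)$ neighbors $z\notin D_2$, and each of these has at least $\Delta/(2k)$ neighbors $w\notin D_1$. Among these pairs $(z,w)$, at most $\Delta^2/k^3$ have $w$ unrelated to $v$, and at most $\Delta^2/k^3$ have $w\in Y$. Each $w$ occurs at most $\Delta$ times. So $v$ is related to at least $\Delta/(5k^2)$ core vertices, and hence to at least $\Delta/k^9$ vertices of one core $X_i^\circ$. Put $v$ in $X_i$.
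\end{proof}

Next we choose a set $U\subseteq V(G)$, starting with $U=\emptyset$. Write $V_i=X_i\setminus U$. Suppose that a bundle between $V_i$ and $V_j$, where $i=j$ is allowed, has fewer than $L\Delta$ edges, and some vertex meets at least $\Delta/L^3$ of them. Then move that vertex to $U$, and repeat. Bundles only shrink, so each pair $i,j$ causes at most $L^4$ moves.

From now on, unless another partition is specified, the \emph{parts} are $V_0,\dots,V_p$ and the singletons of $U$. A bundle meeting $U$ is a \emph{star bundle}. There are at most $k^{14}$ other bundles. Such a bundle is \emph{thick} if it has at least $L\Delta$ edges and \emph{thin} otherwise; we use the same words for its edges. Let $F$ be the union of the thin and star bundles. By construction,
\begin{equation}\label{eq:U}
 |U|\le L^5,\qquad d_B(v)<\Delta/L^3\quad(B\text{ thin}),\qquad
 d_F(v)\le\Delta/L^2\quad(v\notin U).
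\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}
In a $\Delta$-coloring of $\hG$, let $F_c$ be the set of edges of $F$ with color $c$. The \emph{profile} of a color lists its number of edges in each bundle. We call the coloring \emph{prepared} if the following hold.
\begin{enumerate}
\item[(P1)] Every $F_c$ is a matching, and every color has exactly $|V_i|$ ends in $V_i$ for each $i\in[p]$.
\item[(P2)] Every color has $(1\pm\eps^2)|B|/\Delta$ edges in each thick bundle $B$.
\item[(P3)] We have $|F_c|\le L^6$, and $V(F_c)$ meets at most $2\eps^2|B|$ edges of each thick bundle $B$.
\item[(P4)] If $F_c$ has no edge inside $U$, then it has at most $k^{15}L$ thin edges.
\item[(P5)] At most $\Delta^{1/1000}$ distinct profiles occur.
\end{enumerate}
By (P1), every $F_c$ covers $U$.

\begin{theorem}\label{thm:boundary}
In polynomial time one can find a set $S$ with $U\subseteq S\subseteq V(\hG)$ and $|S|\le L^{O(1)}$ that has the following property. Let $\cP$ consist of the singletons of $S\cap V(G)$ and the nonempty sets $V_i\setminus(S\cup W)$. If $G$ has an outline $\Delta$-coloring for $\cP$, then $\hG$ has a prepared coloring.
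\end{theorem}

\begin{theorem}\label{thm:extend}
If $\hG$ has a prepared coloring, then $\chi'(G)\le\Delta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Delta<L^{C_0}$, then $n\le k^{O(1)}$ and we take the partition into singletons. Otherwise take the partition $\cP$ of Theorem~\ref{thm:boundary}, which has $k^{O(1)}$ parts. An outline coloring for $\cP$ gives a proper coloring by Theorems~\ref{thm:boundary} and~\ref{thm:extend}. The converse is immediate.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:four}}
Here $k\ge2$ is arbitrary, $K=k^C$, and the notation of Section~\ref{sec:setup} is not in force.

\begin{lemma}\label{lem:critical}
Let $H$ be a $\Delta$-critical graph of order at most $k\Delta$. Then $V(H)$ has a partition $\cP$ into at most $K$ parts, with no outline $\Delta$-coloring, such that fewer than $\Delta$ edges join any two parts and fewer than $\Delta$ pendant edges of $\hH$ meet any part.
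\end{lemma}
\begin{proof}
Choose a partition $\cP$ with no outline coloring and as few parts as possible. Theorem~\ref{thm:main} gives $|\cP|\le K$. Say that a coloring of $\hH$ is \emph{correct on $X$} if the number of ends of every color in $X$ is congruent to $|X|$ modulo~2. By Lemma~\ref{lem:parity}, a partition has an outline coloring if and only if some coloring is correct on all its parts.

Let $E_0$ be a set of at least $\Delta$ edges, each with exactly one end in $X\subseteq V(H)$. Any coloring can be made correct on $X$ by recoloring $E_0$. Indeed, uncolor $E_0$. As $X$ contains $\Delta|X|$ ends, the number of colors with the wrong parity is congruent to $|E_0|$. Give one edge to each such color, and give the remaining even number of edges to color~1.

Suppose that at least $\Delta$ edges join two parts $X,Y$. By minimality, some coloring is correct on $X\cup Y$ and on all other parts. Recoloring the edges between $X$ and $Y$ makes it correct on $X$, and hence on $Y$, a contradiction.

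Suppose that at least $\Delta$ pendant edges meet a part $X$. Choose an edge $xy$ of $H$ with $x\in X$, color $H-xy$ properly, and give $xy$ a color missing at $y$. Color the pendant edges so that every vertex of $H$ other than $x$ sees every color once. The coloring is correct on all parts except possibly $X$. Recoloring the pendant edges at $X$ gives a contradiction.
\end{proof}

We use the following result. It is \cite[Proposition~4.4]{CFS} with at most four parts, one of them the set of leaves. Hypothesis~(5) of that proposition is then vacuous, and hypotheses (2)--(4) are verified in the proof of \cite[Theorem~2.2]{CFS} without any bound on the order.

\begin{theorem}[Chen, Folz and Shan]\label{thm:three}
There are constants $0<\alpha<1$ and $\Delta_1$ with the following property. Let $\Delta\ge\Delta_1$, and let $H$ be a graph of maximum degree at most $\Delta$ with no $\Delta$-overfull set. Let $V(H)=U\cup V_1\cup\dots\cup V_r$ be a partition with $1\le r\le3$, and let $J$ be obtained from $\hH$ by deleting the edges inside the sets $V_i$. Suppose that $|U|\le\alpha\Delta$, $e(J)\le\alpha\Delta^2$, and $d_J(v)\le\alpha\Delta$ for $v\notin U$. Suppose also that $\chi'(H-e)\le\Delta$ for some edge $e$ inside some $V_i$. Then $J$ has a proper $\Delta$-coloring in which each color misses an even number of vertices of each $V_i$.
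\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Take $C'$ large. Let $H$ be a $\Delta$-critical subgraph of $G$, and let $\cP$ be given by Lemma~\ref{lem:critical}. Fewer than $K\Delta$ edges of $\hH$ leave a part $X$. The same bound holds in $G$, since at most $\Delta|X|-2e(H[X])$ edges of $G$ leave $X$. By simplicity, $|X|(\Delta-|X|)<K\Delta$. Hence either $|X|<2K$ or $|X|>\Delta-2K$; call $X$ \emph{large} in the second case. Some part is large, because $|V(H)|>\Delta>2K^2$.

Suppose that at most three parts are large. Let $U$ consist of the vertices in the other parts and the vertices having at least $\alpha\Delta/2$ edges of $\hH$ that leave their part. Then $|U|\le2K^2+2K^2/\alpha$. Let $V_1,\dots,V_r$ be the large parts with $U$ removed. The graph $J$ of Theorem~\ref{thm:three} has at most $(K^2+|U|)\Delta$ edges, and its degrees outside $U$ are at most $\alpha\Delta/2+|U|$. Each $V_i$ spans an edge, so that theorem applies. Color the edges inside the $V_i$ arbitrarily. The resulting coloring is correct on each $V_i$ and at each vertex of $U$, and hence on each part of $\cP$. This contradicts Lemma~\ref{lem:parity}.

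We therefore have four large parts. Put $q=2\lfloor\Delta/2\rfloor+2$. By \eqref{eq:CFS}, $n\ge4q+1$. By moving at most $8K+9$ vertices among these four sets and their complement, we can give each set at least $q$ vertices and make the complement nonempty. At most $(9K+9)\Delta$ edges then leave each set.
\end{proof}

\section{Preliminaries}\label{sec:prelim}
We use the Chernoff--Hoeffding inequalities for sums of independent bounded random variables~\cite{Hoe}, and the following standard facts~\cite{Sch}.
\begin{enumerate}
\item[(F1)] Let $f$ be a function with total sum zero on the vertices of a digraph. There is a flow with values in $[0,1]$ and net outflow $f(v)$ at each $v$ if and only if, for every vertex set $Q$, the sum $f(Q)$ is at most the number of arcs leaving $Q$.
\item[(F2)] A real flow with integer net outflows can be rounded, up or down on each arc, to an integer flow with the same net outflows. Consequently, an integer circulation $z$ is a sum of $t$ integer circulations, each within $1$ of $z/t$ on every arc. Negative values are allowed here.
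\item[(F3)] A fractional matching in a bipartite multigraph is a convex combination of matchings. A bipartite multigraph of maximum degree $\ell$ has a proper $\ell$-coloring (K\"onig's theorem).
\end{enumerate}

Suppose that some of the ends of two colors are arranged in disjoint pairs. Following the pairs divides the edges of these colors into \emph{trails}. To \emph{switch} a trail is to interchange the two colors on it.

\subsection{Outline colorings and parity}
\begin{lemma}\label{lem:parity}
Let $G$ have maximum degree at most $\Delta$, and let $\cP$ be a partition of $V(G)$. The following are equivalent.
\begin{enumerate}
\item $G$ has an outline $\Delta$-coloring for $\cP$.
\item In some $\Delta$-coloring of $\hG$, every color has exactly $|X|$ ends in each $X\in\cP$.
\item In some $\Delta$-coloring of $\hG$, the number of ends of every color in each $X\in\cP$ is congruent to $|X|$ modulo~2.
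\end{enumerate}
\end{lemma}
\begin{proof}
In an outline coloring, the total shortfall of all colors in $X$ equals the number of pendant edges at $X$. So (1) implies (2). Clearly (2) implies (1) and (3).

Assume (3), and let $n_c(X)$ count the ends of color $c$ in $X$. Among colorings as in (3), choose one minimizing $\sum_{c,X}n_c(X)^2$. The average of $n_c(X)$ over $c$ is $|X|$. If (2) fails, then $n_a(X)\ge n_b(X)+4$ for some $a,b,X$. In every part, pair $a$-ends with $b$-ends as far as possible. In each part other than $X$, pair the remaining ends among themselves; their number is even. At least four $a$-ends in $X$ are unpaired, and one or two trails together contain exactly two of them. Switch these trails. All parities are preserved, $|n_a-n_b|$ decreases on $X$, and it increases on no part. This contradicts minimality.
\end{proof}

\subsection{Balancing colors}
The next lemma combines the trail splitting of \cite[Lemma~3.3]{CFS} with the rounding argument of Beck and Fiala~\cite{BF}.

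\begin{lemma}\label{lem:balance}
Let $J$ be a multigraph, let $V_1,\dots,V_p$ be disjoint vertex sets, and let $F\subseteq E(J)$ and $S\subseteq V(J)$. Call a $\Delta$-coloring \emph{valid} if every color has exactly $|V_i|$ ends in each $V_i$ and the restriction to $F$ is proper at every vertex of $S$. Let $m$ weight functions from the ends to $[0,1]$ be given, each constant on the ends of $F$ at any one vertex of $S$. If a valid coloring exists, then there is one in which, for each weight function, the total weight of every color is within $m^2(4p+2)$ of the average over all colors.
\end{lemma}
\begin{proof}
Let $w_c\in\mathbb R^m$ be the vector of total weights of color $c$. Choose a valid coloring minimizing $\sum_c\|w_c\|_2^2$, and fix colors $a,b$. Whenever an $a$-end and a $b$-end of $F$ lie at the same vertex of $S$, pair them and call the pair \emph{forced}. In each $V_i$, pair the remaining $a$-ends with the remaining $b$-ends. Choose these pairs to maximize the number of trails. Switching any set of trails preserves validity.

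Traverse a trail. If it passed twice from color $a$ to color $b$ through unforced pairs in the same $V_i$, then exchanging partners in these pairs would split it into two trails. The same holds with the colors reversed. Thus a trail has at most $2p$ unforced pairs, and at most two unpaired ends. Forced pairs contribute nothing to $w_a-w_b$. Hence $w_a-w_b=\sum_ju_j$, where the contribution $u_j$ of the $j$th trail satisfies $\|u_j\|_\infty\le4p+2$.

Consider the polytope defined by $-1\le x_j\le1$ and $\sum_jx_ju_j=0$. At a vertex of this polytope, at most $m$ coordinates differ from $\pm1$. Round each to a nearest sign, and switch the trails with sign $-1$. The new difference has maximum norm at most $m(4p+2)$, and $w_a+w_b$ is unchanged. By minimality, the original difference had Euclidean norm at most $m^{3/2}(4p+2)$.
\end{proof}

\subsection{Detecting outline colorings}
\begin{lemma}\label{lem:decide}
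The existence of an outline $\Delta$-coloring for a partition $\cP$ with $K\ge2$ parts can be decided in time $2^{K^{O(1)}}(n+\Delta)^{O(1)}$.
\end{lemma}
\begin{proof}
Use the $m\le(K+1)^2$ bundles of $\cP\cup\{W\}$, and let $b$ be the vector of their sizes. Call a nonnegative integer vector indexed by the bundles \emph{feasible} if it gives exactly $|X|$ ends in each $X\in\cP$. By Lemma~\ref{lem:parity}, we must decide whether $b$ is a sum of $\Delta$ feasible vectors.

If it is, apply Lemma~\ref{lem:balance} with $F=S=\emptyset$ and, for each bundle, weight $1/2$ on its ends. We may then take the summands within $M=m^2(4K+2)$ of $b/\Delta$ in maximum norm. The Steinitz lemma~\cite{GS} says that vectors in $\mathbb R^m$ of norm at most $M$ with sum zero can be ordered so that all partial sums have norm at most $mM$. So we may assume that the $i$th partial sum is within $mM$ of $ib/\Delta$. There are at most $(2mM+1)^m$ candidates for each $i$, and dynamic programming decides whether a suitable sequence exists. This use of the Steinitz lemma follows~\cite{EW}.
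\end{proof}

\section{Proof of Theorem~\ref{thm:boundary}}\label{sec:boundary}
We first show that, when color classes are small, it is enough to make the coloring proper at a few vertices.

\begin{lemma}\label{lem:proper}
Let $m\ge10$ be an integer, and let $F$ be a multigraph of multiplicity at most $m$ with a vertex partition into at most $m$ parts. In polynomial time one can find a set $S'$ of at most $m^{15}$ vertices with the following property. Every coloring of $F$ that is proper at the vertices of $S'$, and has at most $m$ edges of each color, can be made proper by permuting the colors within bundles.
\end{lemma}
\begin{proof}
Put $r=m^3$. For each bundle $B$, repeat the following $r$ times, stopping if no edge is left: choose a vertex of maximum degree in what is left of $B$, and delete its edges. Let $\delta_B$ be the maximum degree of the final remainder. Each step deleted at least $\delta_B$ edges. Let $S_1$ be the set of all chosen vertices, so $|S_1|\le m^5$.

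We divide the edges not inside $S_1$ into \emph{classes}. Each class has a \emph{pool}, which contains it and lies in the same bundle.
\begin{enumerate}
\item[(a)] The edges of $B$ avoiding $S_1$ form a class. Its pool consists of these edges and $\delta_B$ of the edges deleted at each step. If the pool has size $\theta$, then $\delta_B\le\theta/r$. The class has maximum degree at most $\theta/r$, and the pool has maximum degree at most $\theta/r+mr$.
\item[(b)] For $s\in S_1$, the edges of $B$ joining $s$ to vertices outside $S_1$ form a class, which is its own pool. We call $s$ its \emph{center}. Every other vertex meets at most $m$ of its edges.
\end{enumerate}
Call an edge \emph{fixed} if it lies inside $S_1$ or the pool of its class has at most $m^8$ edges. Let $S'$ consist of $S_1$ and the endpoints of the fixed edges. There are at most $m^2+m^6$ classes, so $|S'|\le m^{15}$.

Order the edges with the fixed edges first and the others by nondecreasing pool size. We process the nonfixed edges in turn. Before an edge $e$ is processed, the coloring will be proper at the vertices of $S_1$, and its restriction to the edges before $e$ will be proper. This holds initially, by the choice of $S'$.

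Let $e$ have color $a$ and a pool of size $\theta>m^8$. Let $y\notin S_1$ be an endpoint of $e$. At most $m^6$ edges join $y$ to $S_1$. Every other earlier edge at $y$ lies in a class of type~(a) with pool size at most $\theta$, and at most $m$ such classes meet $y$. So there are at most $m^6+\theta/m^2$ earlier edges at $y$. Exclude from the pool of $e$ all edges having the color of an earlier edge at such an endpoint $y$. Also exclude all pool edges having an endpoint, other than the center in case~(b), that meets an edge of color $a$. The number of excluded edges is at most
\[
 2m(m^6+\theta/m^2)+2m(\theta/r+mr)<\theta .
\]
Exchange the colors of $e$ and a pool edge $e'$ that was not excluded. In case~(b), the colors at the center are merely permuted. At its other endpoints, $e'$ is now the only edge of color $a$. At the endpoints of $e$ outside $S_1$, its new color occurs on no earlier edge. So the two conditions hold for the next edge, and at the end the coloring is proper.
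\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
Let $Z$ be the set of vertices $v$ such that $d_B(v)\ge|B|/L^7$ for some thick bundle $B$. Then $|Z|\le2k^{14}L^7\le L^8$. Apply Lemma~\ref{lem:proper} to $F$ with $m=L^9$, using the partition into the sets $V_i\setminus Z$ and the singletons of $U\cup Z$. Set $S=S'\cup U\cup Z$.

Suppose that $G$ has an outline coloring for $\cP$. Lemma~\ref{lem:parity}(2) gives a coloring of $\hG$ that is valid, in the sense of Lemma~\ref{lem:balance}, for $V_1,\dots,V_p$, $F$ and $S$.

\step{Step 1. Balancing.}
Apply Lemma~\ref{lem:balance} with the following weight functions, each zero on all other ends:
\begin{enumerate}
\item[(i)] for each thick $B$, weight $1/2$ on the ends of $B$;
\item[(ii)] for each thick $B$, weight $d_B(v)/\Delta$ on each end of $F$ at a vertex $v\in Z$;
\item[(iii)] weight $1$ on each end of $F$ outside $U$.
\end{enumerate}
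There are at most $k^{15}$ functions, so each total is within $k^{38}$ of its average. Since $|B|/\Delta\ge L$ for thick $B$, the weights (i) give (P2). By \eqref{eq:U}, the average for (ii) is at most $2|B|/(L^2\Delta)$. Hence, for every color $c$,
\begin{equation}\label{eq:Z}
 \sum_{v\in Z\cap V(F_c)}d_B(v)\le\eps^2|B| .
\end{equation}
The average for (iii) is at most $|U|+2k^{14}L$. So $F_c$ has at most $|U|+k^{15}L$ ends outside $U$, and exactly $|U|$ ends in $U$. In particular $|F_c|\le L^6$. If $F_c$ has no edge inside $U$, then exactly $|U|$ of its ends outside $U$ belong to star bundles. This gives (P4).

\step{Step 2. Reducing the number of profiles.}
We use the argument of Eisenbrand and Shmonin~\cite{ES}. The \emph{refined profile} of a color counts its edges in each of the $m'\le L^{O(1)}$ bundles of the partition into the sets $V_i\setminus S$ and the singletons of $S$. Validity and the conclusions of Step~1 depend only on which refined profiles occur. Any $\Delta$ such profiles whose sum is the vector of bundle sizes are realized by a coloring. Among the colorings using only refined profiles from Step~1, choose one with the least number $\tau$ of distinct refined profiles.

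Suppose that two distinct sets of these $\tau$ profiles have the same size and the same sum. We may assume that the sets are disjoint. Repeatedly replace one copy of every profile in the first set by one copy of every profile in the second, until some profile disappears. This contradicts minimality. Since $\hG$ has at most $k\Delta^2$ edges, it follows that $2^\tau\le(\tau+1)(k\Delta^2+1)^{m'}$. Thus $\tau\le L^{O(1)}\log\Delta$, which gives (P5).

\step{Step 3. Making the boundary proper.}
Recolor $F$ by Lemma~\ref{lem:proper}. This changes no profile, and it changes no set $Z\cap V(F_c)$. Now (P1) holds. The vertices of $V(F_c)\setminus Z$ meet at most $2L^6|B|/L^7\le\eps^2|B|$ edges of a thick bundle $B$. Together with \eqref{eq:Z}, this gives (P3).
\end{proof}

\section{Proof of Theorem~\ref{thm:extend}}\label{sec:extend}
We first extend a few of the sets $F_c$ to matchings covering $V(G)$. The other colors are gathered into groups with a common profile, and each group receives a bipartite subgraph of the correct degree. A random assignment gives nearly correct degrees and exactly correct degree sums in each $V_i$. Flows through common neighbors then remove the errors.

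\subsection{Random bipartitions}
For a bundle $B\subseteq F$, let $\tau(B)=\Delta/L$ if $B$ is thin and $\tau(B)=\Delta/L^7$ if $B$ is a star bundle. Let $V'\subseteq V(G)\setminus U$ contain all but at most $\Delta^{1/10}$ vertices of $G$. Let $H$ be a subgraph of $\hG$ on $V'\cup U\cup W$, and write $B_H=B\cap E(H)$. We call $(H,V')$ a \emph{host} if:
\begin{itemize}
\item $|B_H|\ge(1-\eps)|B|$ for each thick bundle $B$, and every vertex of $V'$ meets at least $(1-\eps)\Delta$ thick edges of $H$;
\item for each bundle $B\subseteq F$, either $B_H=\emptyset$ or $|B_H|\ge\tau(B)/2$.
\end{itemize}
A host has no edge inside $U$. By \eqref{eq:U}, a vertex outside $U$ meets at most $\delta_B|B_H|$ edges of $B_H$, where
\begin{equation}\label{eq:spread}
 \delta_B=2/L\ \text{ for thick }B,\qquad \delta_B=2/L^2\ \text{ for thin }B,\qquad
 \delta_B=\Delta^{-1/2}\ \text{ for star bundles}.
\end{equation}

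A \emph{signing} is a map $\sigma:V(H)\to\{1,-1\}$ that is positive on $U$. An edge \emph{crosses} $\sigma$ if its endpoints have opposite signs. A \emph{direction} is an ordered pair $(X,Y)$ of parts, with $Y\not\subseteq U$, whose bundle $B$ has $B_H\ne\emptyset$. Let $A_\sigma(X,Y)$ be the set of edges of $B_H$ joining a positive vertex of $X$ to a negative vertex of $Y$. Set $\pi_B=1/2$ if $X=Y$ or $X\subseteq U$, and $\pi_B=1/4$ otherwise.

\begin{lemma}\label{lem:sign}
Let $(H,V')$ be a host, and let $\nu_1,\dots,\nu_p$ be integers with $\bigl|\nu_i-|V_i\cap V'|/2\bigr|\le\Delta^{1/10}$. There is a random signing $\sigma$ with the following properties.
\begin{enumerate}
\item In every outcome, exactly $\nu_i$ vertices of $V_i\cap V'$ are positive for each $i\in[p]$, and $|A_\sigma(X,Y)|=(1\pm\eps)\pi_B|B_H|$ for every direction.
\item The signs of any four or fewer vertices outside $U$ are within total variation distance $2\eps$ of independent uniform signs.
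\item Every event has at most $\Delta^{p+1}$ times the probability that it has when the signs outside $U$ are independent and uniform.
\end{enumerate}
\end{lemma}
\begin{proof}
First choose $\sigma$ uniformly among the signings with the prescribed numbers $\nu_i$. As $|V_i\cap V'|\ge\Delta/k^{10}$, any four signs outside $U$ are within distance $\Delta^{-1/2}$ of independent uniform signs. Under independent uniform signs, an edge of $B_H$ lies in $A_\sigma(X,Y)$ with probability $\pi_B$, and these events are independent for two edges that share no vertex outside $U$. Hence
\[
 \mathbb E\bigl(|A_\sigma(X,Y)|-\pi_B|B_H|\bigr)^2\le(2\delta_B+\Delta^{-1/2})|B_H|^2 .
\]
There are at most $k^{14}$ directions avoiding $U$ and at most $L^6$ others. By Chebyshev's inequality, the estimate in (1) fails for some direction with probability at most
\[
 80k^{14}/(L\eps^2)+48L^6\Delta^{-1/2}/\eps^2\le\eps .
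\]
Condition on no failure. Then (1) and (2) hold. Under independent uniform signs, each prescribed number $\nu_i$ occurs with probability $\Omega(n^{-1/2})\ge1/\Delta$. This gives (3).
\end{proof}

Let $T$ be a set of vertices outside $U$, with weights in $[0,k]$ of total at most $k\Delta$. Take $j\le3$ independent signings from Lemma~\ref{lem:sign}. By (3) and Hoeffding's inequality, with probability at least $1-\exp(-\Delta^{1/4})$ each sign pattern receives a $2^{-j}$ share of the total weight, up to an error of $\Delta^{2/3}$. Call a family of signings \emph{typical} if this holds for any $j\le3$ of its members and each of the following sets $T$:
\begin{itemize}
\item $V_i\cap V'$, $X_i^\circ\cap V'$, and the vertices of $X_i^\circ\cap V'$ related to a given vertex, for $i\in[p]$;
\item the neighbors of a vertex of $V'$ through thick edges of $H$, weighted by multiplicity, and those of them that lie in a given one of $D_0,D_1,D_2$;
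\item the common neighbors of two vertices of $V'$ through thick edges of $H$.
\end{itemize}
A family of at most $\Delta$ independent signings is typical with probability $1-o(1)$.

Let $\sigma,\sigma'$ belong to a typical family, possibly with $\sigma=\sigma'$. A \emph{cell} is the set of vertices of some $V_i\cap V'$, $i\in[p]$, that have given values of $\sigma$ and $\sigma'$. Let $E'$ be the set of thick edges of $H$ crossing both signings. Typicality, Lemma~\ref{lem:clusters} and the definition of a host give the following.
\begin{enumerate}
\item[(T1)] Every vertex of $V'$ meets $(1\pm2\eps)\Delta/2$ thick edges of $H$ that cross $\sigma$.
\item[(T2)] Two related vertices in a cell have at least $\Delta/(9k^4)$ common neighbors through $E'$.
\item[(T3)] Every $v\in V'\cap(D_{j+1}\setminus D_j)$ has at least $\Delta/21$ edges of $E'$ to $D_j$.
\item[(T4)] Let $Y\subseteq V_i$ be a cell and let $Y^\circ=Y\cap X_i^\circ$. Every vertex of $Y$ is related to at least $\Delta/k^{10}$ vertices of $Y^\circ$, and every vertex of $Y^\circ$ to at least $\frac34|Y^\circ|$ of them.
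\end{enumerate}

\subsection{Correcting degrees}
\begin{lemma}\label{lem:flow}
In this setting, let $0<\rho\le1$, and let $R$ be a digraph on $V'\cup W$ satisfying the following conditions.
\begin{enumerate}
\item Every vertex meets at most $k\rho\Delta$ arcs.
\item For distinct related vertices $u,v$ in a cell, there are at least $\rho^2\Delta/k^5$ directed paths of length two from $u$ to $v$.
\item Every $v\in V'\cap(D_{j+1}\setminus D_j)$ has at least $\rho\Delta/k$ arcs to $D_j$ and at least $\rho\Delta/k$ arcs from $D_j$.
\end{enumerate}
Let $f:V'\to\mathbb R$ have sum zero on each cell, with $|f|\le\rho\Delta/k^{36}$. Then $R$ has a flow with values in $[0,1]$ and net outflow $f(v)$ at each $v\in V'$. If $f$ is integral, the flow can be taken integral.
\end{lemma}
\begin{proof}
Identify $W$ to a single vertex with net outflow $-f(V')$. The conditions are preserved when all arcs are reversed. By (F1) and (F2), it therefore suffices to show that $|f(Q)|\le e^+$ for each $Q\subseteq V'$, where $e^+$ is the number of arcs leaving $Q$. Put $\beta=e^+/(\rho\Delta)$.

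Let $Y$ be a cell. Let $T$ be one of $Y\cap Q$ and $Y\setminus Q$ that contains at most half of $Y^\circ$. Then $|f(Y\cap Q)|=|f(T)|$. We count related pairs between $T$ and $Y\setminus T$ using (T4). If $|T\cap Y^\circ|\le\Delta/(2k^{10})$, each vertex of $T$ lies in at least $\Delta/(2k^{10})$ such pairs. Otherwise each vertex of $T\cap Y^\circ$ lies in at least $|Y^\circ|/4$ such pairs, giving at least $\Delta^2/(8k^{20})$ in all. In both cases there are at least $|T|\Delta/k^{22}$ pairs.

Each pair gives at least $\rho^2\Delta/k^5$ directed paths of length two from $Q$ to its complement. Each path contains an arc leaving $Q$, and each arc lies in at most $2k\rho\Delta$ paths. Hence $|T|\le2k^{28}\beta$.

Now put $s_j=|Q\cap D_j|$, so that $s_0=0$. By (3) and (1),
\[
 (s_{j+1}-s_j)\rho\Delta/k\le e^++k\rho\Delta s_j .
\]
Thus $s_3\le k^7\beta$. Every vertex of $V'$ lies in $D_3$ or in one of at most $16k^6$ cells. Therefore $|f(Q)|\le(32k^{34}+k^7)\beta\max|f|\le e^+$.
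\end{proof}

Degrees will be exchanged between two groups at a time. The next lemma divides the errors among the pairs of groups.

\begin{lemma}\label{lem:plan}
Let $t\ge4$, and let $r_1,\dots,r_t$ be integer functions on a finite set $X$, with $|r_g|\le M$ and $\sum_gr_g=0$. There are integer functions $f_{gh}=-f_{hg}$ on $X$, for $g\ne h$, such that
\[
 \sum_{h\ne g}f_{gh}=r_g,\qquad |f_{gh}|=O(M/t+t).
\]
Suppose further that $\sigma_1,\dots,\sigma_t:X\to\{1,-1\}$ are given, that any three of them take each sign pattern on at least $|X|/10$ elements, and that $r_g$ has sum zero on each level set of $\sigma_g$. Then we may also require that $f_{gh}$ have sum zero on each of the four level sets of $(\sigma_g,\sigma_h)$.
\end{lemma}
\begin{proof}
At each element, round the flow $(r_g-r_h)/t$ on the complete graph on $[t]$ by (F2). This proves the first assertion, with $|f_{gh}|\le2M/t+1$.

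Let $\Gamma$ be the complete $t$-partite graph whose $g$th class is $\{(g,1),(g,-1)\}$. Let $s((g,a),(h,b))$ be the sum of $f_{gh}$ over the elements with $\sigma_g=a$ and $\sigma_h=b$. By the hypothesis on $r_g$, this is an integer circulation on $\Gamma$. We express it as an integer combination of directed triangles with small coefficients.

By (F2), split $s$ into $t$ integer circulations whose entries are bounded by $N=(2M/t+1)|X|/t+1$. Consider the $j$th of them. Let $o,o'$ be the nodes of class $j$, let $u,u'$ be those of class $j+1$, and let $x_0$ be a node of class $j+2$, with indices modulo $t$. For each $x$ outside classes $j$ and $j+1$, subtract a multiple of the triangle $o'xu$ to clear the edge $o'x$. At $o'$, only $o'u$ and $o'u'$ now carry flow. Their values are opposite and have size at most $N$. Clear them using equal multiples of $o'ux_0$ and $o'x_0u'$. All entries are now bounded by $3N$. Finally, clear every edge $xy$ avoiding class $j$ with a multiple of $oxy$. What remains is a circulation on the star at $o$, so it is zero. Every triangle used meets class $j$. Summing over $j$, we obtain $s$ with coefficients $O(N)$.

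Consider a triangle $(g,a),(h,b),(i,c)$ and an element $v$ with these three signs. Decreasing $f_{gh}(v),f_{hi}(v),f_{ig}(v)$ by one, while keeping antisymmetry, subtracts this triangle from $s$. It changes no sum $\sum_hf_{gh}(v)$. Distribute the coefficient of each triangle as evenly as possible among the at least $|X|/10$ suitable elements. Each receives $O(M/t^2+1)$. A value $f_{gh}(v)$ is affected by $t-2$ triangles, so the required bound holds, and now $s=0$.
\end{proof}

\subsection{Completing the coloring}
\begin{proof}[Proof of Theorem~\ref{thm:extend}]
Fix a prepared coloring. We orient each profile as follows. Edges with one endpoint in $U$ are directed away from $U$. Edges between distinct sets $V_i,V_j$ are divided as evenly as possible between the two orders. Edges inside $V_i$ count for $(V_i,V_i)$. Let $x_c(X,Y)$ be the resulting number of edges of color $c$ from $X$ to $Y$. For a thick bundle $B$, (P2) gives
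\begin{equation}\label{eq:x}
 x_c(X,Y)=(1\pm2\eps^2)\,2\pi_B|B|/\Delta .
\end{equation}

\step{Step 1. Rare colors and groups.}
Initially no color is \emph{rare}. While some bundle $B\subseteq F$ has at least one but fewer than $\tau(B)$ edges with nonrare colors, declare the colors of these edges rare. Each bundle is treated at most once. Then set $\ell=\lceil\Delta^{99/100}\rceil$, and divide the nonrare colors of each profile into \emph{groups} of exactly $\ell$ colors. Declare the fewer than $\ell$ leftover colors of each profile rare as well.

By (P3) and (P5), the leftover colors have at most $\Delta^{1/1000}\ell L^6\le\Delta/(2L^7)$ edges in $F$. Thus each bundle $B\subseteq F$ has either no edge or at least $\tau(B)/2$ edges with nonrare colors. The number of rare colors is at most
\[
 k^{14}\Delta/L+|U|k^7\Delta/L^7+k|U|^2+\Delta^{1/1000}\ell\le\eps^3\Delta .
\]
Number the groups $1,\dots,t$. Then $t\ell=(1\pm\eps)\Delta$.

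\step{Step 2. Matchings for the rare colors.}
For each rare color $c$ in turn, we extend $F_c$ by thick edges to a matching $M_c$ of $\hG$ that covers $V(G)$. These matchings will be edge-disjoint, and each will have at most $k^{15}|B|/\Delta$ edges in each thick bundle $B$. Together they use at most $\eps^2|B|$ edges of $B$.

Let $V'=V(G)\setminus V(F_c)$, and let $H$ consist of the unused thick edges that avoid $V(F_c)$. By (P3) and \eqref{eq:U}, this is a host. Set $\nu_i=\sum_Yx_c(V_i,Y)$, summing over thick directions only. By (P1), color $c$ has exactly $|V_i\cap V'|$ ends of thick edges in $V_i$. So the corresponding sum $\sum_Yx_c(Y,V_i)$ is $|V_i\cap V'|-\nu_i$, and $\nu_i$ is within $p+1$ of $|V_i\cap V'|/2$. Take a typical signing $\sigma$ from Lemma~\ref{lem:sign}.

Give each edge of $A_\sigma(X,Y)$ the weight $x_c(X,Y)/|A_\sigma(X,Y)|$. By \eqref{eq:x}, this is $(1+O(\eps))2/\Delta$. By (T1), the total weight $w(v)$ at each $v\in V'$ is $1+O(\eps)$. By the choice of $\nu_i$, the function $1-w$ has sum zero on each cell, where we take $\sigma'=\sigma$. Replace every crossing edge by two opposite arcs. By (T2) and (T3), Lemma~\ref{lem:flow} applies with $\rho=1$ and $f(v)=\sigma(v)\Delta(1-w(v))$. Add to the weight of each edge $1/\Delta$ times its net flow from its positive to its negative endpoint. The new weights lie in $[0,4/\Delta]$ and have sum one at each vertex of $V'$.

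By (F3), these weights are the edge probabilities of a random matching $M$ that covers $V'$ and crosses $\sigma$. Choose an outcome with $\sum_B|M\cap B|/|B|\le4k^{14}/\Delta$, where the sum is over thick bundles. Set $M_c=F_c\cup M$.

For a thick direction, put $z_c(X,Y)=x_c(X,Y)-|M\cap A_\sigma(X,Y)|$. Since $M$ covers the $\nu_i$ positive vertices of $V_i\cap V'$ and all its negative vertices,
\begin{equation}\label{eq:z}
 \sum_Yz_c(V_i,Y)=\sum_Yz_c(Y,V_i)=0\qquad(i\in[p]).
\end{equation}

\step{Step 3. The demands of the groups.}
From now on, let $H$ be $\hG$ with all the matchings $M_c$ removed, and let $V'=V(G)\setminus U$. By Steps~1 and~2 this is a host. Every vertex of $G$ has degree $t\ell$ in $H$.

Let $z$ be the sum of the $z_c$. Then $|z(X,Y)|\le\eps^2|B|$ for each direction of a thick bundle $B$. By \eqref{eq:z}, $z$ is a circulation on the digraph with two nodes for each $V_i$, $i\in[p]$, one for tails and one for heads, and a single node for $V_0$. By (F2), write $z$ as a sum of $t$ integer circulations $z^1,\dots,z^t$, each within $1$ of $z/t$. Extend them by zero to the other directions.

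Let $x^g$ be the oriented profile of the colors in group $g$. Set
\[
 y^g=\ell x^g+z^g,\qquad \nu_i^g=\sum_Yx^g(V_i,Y).
\]
Summing $y^g(X,Y)$ over all groups and all directions of a bundle $B$ gives $|B_H|$. For $i\in[p]$ and $u\in U$, (P1) gives
\begin{equation}\label{eq:sums}
 \sum_Yy^g(V_i,Y)=\ell\nu_i^g,\qquad
 \sum_Yy^g(Y,V_i)=\ell(|V_i|-\nu_i^g),\qquad
 \sum_Yy^g(\{u\},Y)=\ell .
\end{equation}
Also $\nu_i^g$ is within $|U|+p+1$ of $|V_i|/2$. For a thick bundle, \eqref{eq:x} gives
\begin{equation}\label{eq:y}
 y^g(X,Y)=(1\pm\eps)\,2\pi_B|B|\ell/\Delta .
\end{equation}
For every other bundle, $y^g(X,Y)$ is a multiple of $\ell$ and is at most $L^6\ell$. In all cases, a nonzero demand $y^g(X,Y)$ lies between $\ell$ and $\Delta^{-1/200}|B_H|$.

Choose independent signings $\sigma_1,\dots,\sigma_t$ from Lemma~\ref{lem:sign}, using the numbers $\nu_i^g$ for $\sigma_g$. A \emph{slot} $j$ consists of a group $g$ and a direction $(X,Y)$ with $y^g(X,Y)>0$. Write $y_j=y^g(X,Y)$ and $A_j=A_{\sigma_g}(X,Y)$. Let $j$ be a slot of a bundle $B$, and let $e,e'\in B_H$. By Lemma~\ref{lem:sign}(2), $\mathbb P(e\in A_j)$ is within $2\eps$ of $\pi_B$, and $\mathbb P(e,e'\in A_j)\ge1/16-2\eps$. Apply Hoeffding's inequality to the independent contributions of the groups. Each of the estimates
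\begin{equation}\label{eq:rows}
 \sum_{j:\,e\in A_j}y_j=(1+O(\eps))\pi_B|B_H|,\qquad
 \sum_{j:\,e,e'\in A_j}y_j\ge|B_H|/20
\end{equation}
fails with probability at most $2\exp(-\eps^2\Delta^{1/200})$. Fix a typical family of signings for which \eqref{eq:rows} holds for all $B,e,e'$.

\step{Step 4. Assigning edges to groups.}
We assign every edge $e$ of $H$ to a slot $j$ with $e\in A_j$, so that slot $j$ receives exactly $y_j$ edges. Fix a bundle $B$ with $B_H\ne\emptyset$. For each of its slots, put $\omega_j=y_j/(\pi_B|B_H|)$.

Let $B'\subseteq B_H$, and let $y_j'$ be numbers such that
\begin{equation}\label{eq:frac}
 \sum_jy'_j=|B'|,\qquad y'_j/|A_j\cap B'|=(1+O(\eps))\omega_j .
\end{equation}
We claim that there are weights $w_j(e)=(1+O(\eps))\omega_j$, for $e\in A_j\cap B'$, with total one at each edge of $B'$ and total $y_j'$ at each slot. Start with $w_j(e)=y_j'/|A_j\cap B'|$. The slot totals are correct. By \eqref{eq:rows}, the total at $e$ is $1+\eta_e$, where $\eta_e=O(\eps)$ and $\sum_e\eta_e=0$. For each unordered pair $\{e,e'\}\subseteq B'$, transfer weight $(\eta_e-\eta_{e'})/|B'|$ from $e$ to $e'$. Divide this transfer among their common slots in proportion to $y_j$. The slot totals are unchanged, and each edge $e$ loses exactly $\eta_e$. By \eqref{eq:rows}, each $w_j(e)$ changes by $O(\eps)\omega_j$. This proves the claim.

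By Lemma~\ref{lem:sign}(1), the claim applies to $B'=B_H$ and $y'=y$. Let $w_j(e)$ be the resulting weights. For thick edges, \eqref{eq:y} gives $w_j(e)=(1+O(\eps))2\ell/\Delta$.

Set $\theta=\Delta^{-1/5}$. Independently for each edge $e$ of $H$, leave it \emph{open} with probability $\theta$, and otherwise assign it to slot $j$ with probability $w_j(e)$. Each assigned thick edge also chooses a uniformly random \emph{partner} among the $t-1$ groups other than its own. Each of the $\Delta^{O(1)}$ estimates used below fails with probability at most $\exp(-\Delta^{1/10})$ by the Chernoff bounds. We fix an outcome in which they all hold.

Let $B'$ be the set of open edges of $B_H$, and let $y'_j$ be the unfilled demand of slot $j$. Since $y_j\ge\ell$, we have $y_j'=(1\pm\eps)\theta y_j$ and $|A_j\cap B'|=(1\pm\eps)\theta|A_j|$. So \eqref{eq:frac} holds. By the claim and (F2), the open edges can be assigned so as to fill every slot exactly. Let $H_g$ consist of the edges assigned to slots of group $g$. All these edges cross $\sigma_g$.

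By \eqref{eq:sums}, every vertex of $U$ has degree $\ell$ in $H_g$. For $v\in V'$, put $r_g(v)=d_{H_g}(v)-\ell$. Then $\sum_gr_g=0$. Again by \eqref{eq:sums}, $r_g$ has sum zero on the positive vertices of $V_i$, and on its negative vertices, for each $i\in[p]$.

We bound $r_g(v)$. By (T1), the expected number of thick edges at $v$ randomly assigned to group $g$ is $(1+O(\eps))\ell$. For thin edges, we have $w_j(e)\le5y_j/|B_H|$. By \eqref{eq:spread} and (P4), their expected number is at most $10L^{-2}\cdot k^{15}L\ell\le\eps\ell$. The actual numbers differ from their expectations by at most $\Delta^{2/3}$. At most $k|U|$ edges at $v$ lie in star bundles, and at most $2\theta\Delta$ were open. Hence $|r_g(v)|=O(\eps\ell)$.

\step{Step 5. Making the degrees exact.}
Apply Lemma~\ref{lem:plan} to the functions $r_g$ on each $V_i$, $i\in[p]$; typicality gives the hypothesis on sign patterns. On $V_0\cap V'$, use only its first assertion. With $\rho=t^{-2}$, we obtain integer functions $f_{gh}$ on $V'$ such that
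\[
 |f_{gh}|=O(\eps\ell/t+t)\le\rho\Delta/k^{36},
\]
and $f_{gh}$ has sum zero on each cell of $\sigma_g,\sigma_h$.

For $g<h$, define a digraph $R_{gh}$ as follows. Take the thick edges that cross both $\sigma_g$ and $\sigma_h$, were randomly assigned to one of these two groups, and chose the other as partner. Direct those of group $g$ from their $\sigma_g$-positive endpoint to their $\sigma_g$-negative endpoint. Direct those of group $h$ the opposite way. Different pairs of groups use disjoint sets of edges.

A thick edge crossing both signings becomes an arc of $R_{gh}$ in either specified direction with probability $(1+O(\eps))2\rho$, independently of the other edges. By (T2), (T3) and the Chernoff bounds, $R_{gh}$ satisfies the three conditions of Lemma~\ref{lem:flow}. The expectations involved are all at least $\Delta^{9/10}$.

That lemma gives a flow with values $0$ and $1$ and net outflow $\sigma_g(v)f_{gh}(v)$ at each $v\in V'$. Move every edge carrying flow to the other of the groups $g,h$. At a $\sigma_g$-positive vertex, the outgoing arcs belong to $H_g$ and the incoming arcs to $H_h$. At a $\sigma_g$-negative vertex these roles are reversed. In either case the move decreases $d_{H_g}(v)$ by $f_{gh}(v)$ and decreases $d_{H_h}(v)$ by $f_{hg}(v)$. No degree in $U$ changes.

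After doing this for all pairs, every vertex of $G$ has degree exactly $\ell$ in every $H_g$. Each $H_g$ is still bipartite, since its edges cross $\sigma_g$. By K\"onig's theorem, it can be properly colored with the $\ell$ colors of group $g$. Together with the matchings $M_c$, this gives a proper $\Delta$-coloring of $\hG$, and hence of $G$.
\end{proof}

\section{A sharpness construction}\label{sec:sharp}
We chain together pieces of the Petersen multigraph used in \cite[Section~6]{CFS}, and remove parallel edges by the vertex replacement of Meredith~\cite{Mer}.

\begin{proposition}\label{prop:sharp}
For all integers $\Delta\ge3$ and $m\ge2$, there is a class~2 graph of maximum degree $\Delta$ and order $8m\Delta+1$ that has an outline $\Delta$-coloring for every partition into fewer than $m$ parts.
\end{proposition}
\begin{proof}
Let $R$ have vertices $x_i,w_i$ for $i\in\mathbb Z_5$, edges $x_ix_{i+1}$ and $w_iw_{i+2}$, and $\Delta-2$ parallel \emph{spokes} $x_iw_i$ for each $i$. A perfect matching of $R$ has one or five spokes, so it contains four or none of the ten other edges. Hence $R$ has no proper $\Delta$-coloring.

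Let $Q=R-\{x_0,w_0\}$. It consists of the paths $x_1x_2x_3x_4$ and $w_2w_4w_1w_3$ and the spokes between them. Take $m$ copies of $Q$, and join $x_4$ in each copy to $x_1$ in the next. Join a new vertex $y$ to $x_1$ in the first copy and to $x_4$ in the last. Call the added edges \emph{links}, and call the resulting multigraph $G_0$.

Obtain $G$ by replacing each vertex $x_i$ with a copy of $K_{\Delta,\Delta-1}$, attaching its $\Delta$ edges to distinct vertices of the larger side. Then $G$ is simple and has order $8m\Delta+1$. Every color class in a proper $\Delta$-coloring of $K_{\Delta,\Delta-1}$ misses exactly one vertex of the larger side. It follows that a coloring of the $\Delta$ attached edges extends properly over the replacement if and only if their colors are distinct.

Suppose that $G$, and hence $G_0$, has a proper $\Delta$-coloring. In one copy of $Q$, attach pendant edges at $w_2$ and $w_3$ with their missing colors. Every color now covers all eight vertices, so it occurs an even number of times on the four edges leaving the copy. If the two links had different colors, then the pendant edges would have the same two colors. Restoring $x_0$ and $w_0$ would give a proper $\Delta$-coloring of $R$. Thus all links have the same color, which is impossible at $y$. So $G$ is of class~2.

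Now take a partition of $V(G)$ into fewer than $m$ parts. The vertices $w_2$ of two distinct copies $Q',Q''$ lie in the same part. We color a copy by listing the colors on its entering link, the three edges of $x_1x_2x_3x_4$, and its leaving link, followed by the colors along $w_2w_4w_1w_3$. The spokes at $x_i$ receive the $\Delta-2$ colors not yet used at $x_i$. We use
\[
\begin{array}{ll}
(1,2,3,2,1),\ (2,1,2)&\text{for the copies before }Q',\\
(1,2,1,3,2),\ (3,2,1)&\text{for }Q',\\
(2,1,3,1,2),\ (1,2,1)&\text{for the copies after }Q'.
\end{array}
\]
This coloring of $G_0$ is proper except that color~3 occurs twice at the vertex $w_2$ of $Q'$. Color~3 is missing at the vertex $w_2$ of $Q''$. Extending the coloring over the replacements gives an outline coloring for the partition.
\end{proof}

\end{document}
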